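\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}

\begin{document}

\begin{center}
\textbf{ON THE EXISTENCE AND NONUNIQUENESS OF LANDAU DAMPED SOLUTIONS WITH PRESCRIBED FINAL STATES OF FINITE REGULARITY.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\textbf{Abstract.-} The final state problem for the periodic Vlasov-Poisson system near a stable equilibrium has been solved in analytic and Gevrey classes, down to Gevrey 3. We solve it in one space dimension for an open set of final states with only finitely many derivatives, namely those whose first spatial harmonic dominates the others. Each of these final states, even an analytic one, is attained by a continuum of classical solutions that are small in a Sobolev norm of arbitrarily high order. Hence, in contrast with the Gevrey theory, the map from initial data to final states is not injective in any Sobolev space.

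\section{Introduction.}

The electric field of a slightly perturbed collisionless plasma decays in time, although the equations of motion are reversible. This is Landau damping \cite{Landau}. We study it for the Vlasov-Poisson system on $\mathbb T=\mathbb R/2\pi\mathbb Z$:
\begin{equation}\label{VP}
f_t+vf_x+Ef_v=0,\qquad E_x=\rho-1,\qquad \rho=\int_{\mathbb R}f\,dv,\qquad\int_{\mathbb T}E\,dx=0 .
\end{equation}
A solution has the \emph{final state} $f_\infty$ if its profile $F(t,z,v)=f(t,z+vt,v)$ converges to $f_\infty(z,v)$ as $t\to\infty$.

The first nonlinear results started from the final state. Caglioti and Maffei \cite{CM} constructed exponentially damped solutions for analytic final states that are flat enough in $v$. Hwang and Vel\'azquez \cite{HV} did so for small analytic perturbations of linearly stable equilibria. The initial value problem was solved by Mouhot and Villani \cite{MV}, and for wider Gevrey classes in \cite{BMM,GNR}. The final state problem was solved for Gevrey classes of order less than $3$ in \cite{BCGIR}, and for order $3$ by Ionescu, Pausader, Wang and Widmayer \cite{IPWW}. The last paper also proves that small Gevrey-3 initial data are determined by their final states. In that class, Landau damping loses no information.

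In lower regularity one meets chains of plasma echoes, which amplify a velocity frequency $\eta$ by a factor $\exp(c\eta^{1/3})$ (cf. \cite{MV,Bed,Zil,Luo}). There are undamped waves near every equilibrium in $H^s$ for $s<3/2$ \cite{LZ}. Special damped solutions with Sobolev data, built from waves with restricted frequencies, were found in \cite{GNR2}. To our knowledge, two basic questions have remained open. Can one prescribe an open set of final states with finitely many derivatives? And does the final state determine the solution, when the solution is only required to be small in a high Sobolev norm? We show that the answers are yes and no, respectively. We write
\[
|u|_j=\sum_{|\alpha|\le j}\|\jb v\,\partial^\alpha u\|_{L^2(\mathbb T\times\mathbb R)} .
\]

\begin{theorem}\label{result}
Let $s\ge3$ be an integer, and let
\[
f_\infty(z,v)=f_e(v)+\eps\,m(v)\,p(z,v),\qquad p=\sum_{j\ne0}p_j(v)e^{ijz}.
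\]
Here $f_e$ is a linearly stable equilibrium, $m$ is a positive weight such as a Gaussian, $f_e$ and $p$ have $N_0(s)<\infty$ derivatives, and
\begin{equation}\label{dom}
\inf_{v}\Big(|p_1(v)|-\sum_{j\ge2}j^2|p_j(v)|\Big)>0 .
\end{equation}
If $\eps>0$ is small, there is a continuum of distinct classical solutions of (\ref{VP}) such that
\begin{equation}\label{decay}
|F(t)-f_\infty|_s+\|\rho(t)-1\|_{H^s}+\|E(t)\|_{H^s}\le C\eps(1+t)^{-s},\qquad t\ge0 .
\end{equation}
\end{theorem}

The precise hypotheses are in Section \ref{assump}, and the precise statement is Theorem \ref{Texist}. The result covers $f_\infty=M(v)(1+\eps\cos z)$, with $M$ the Maxwellian. This analytic state is therefore attained not only by the exponentially damped solution of \cite{HV}, but by uncountably many other small solutions. We do not know whether (\ref{dom}) can be removed, and we do not claim that our solutions are $C^\infty$.

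As in \cite{HV}, we linearize at $t=\infty$ and look for the field by a fixed point argument. In spaces with polynomial weights, the echoes prevent us from inverting the linearized operator. We invert it up to an obstruction in the first Fourier mode. The operator also has approximate null vectors. They are wave packets that the echo chain absorbs, so that to first order they leave almost no trace in the final state. Their quadratic interaction does leave a trace, and a suitable modulation of a packet cancels the obstruction. The carrier amplitudes of the packets remain free, which gives the nonuniqueness.

Several ideas are borrowed. The commutator estimate and the complex phase construction go back to H\"ormander's work on local solvability \cite{Hor} (cf. \cite{DSZ}). The cancellation of an error by quadratic interactions of faster oscillations is the idea of Nash \cite{Nash} and of convex integration \cite{DS}. Gaining surjectivity by moving to a nontrivial reference trajectory is in the spirit of Coron's return method \cite{Coron}.

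Section \ref{lin} reformulates the problem and explains the difficulty. Section \ref{assump} states the assumptions and some basic estimates. Section \ref{inv} treats the linearized problem, Section \ref{pack} the wave packets, and Section \ref{nonlin} the nonlinear problem.

\section{\label{lin}Linearization near infinity and the echo obstruction.}

Write $E=-\psi_x$ and $H(t,z,v)=\psi(t,z+vt)$. The Vlasov equation and the final condition become
\begin{equation}\label{prof}
F_t+\{F,H\}=0,\qquad F(\infty)=f_\infty,\qquad \{F,H\}=F_zH_v-F_vH_z .
\end{equation}
We expand functions as $u=\sum_k\int\hat u(k,\eta)e^{i(kz+\eta v)}d\eta$ and call the support of $\hat u$ the spectrum of $u$. Let $D=-i\partial_z$ and $D_v=-i\partial_v$. Let $\Sigma=\{k\ge1,\ \eta>0\}$, and let $\Pi$ be the projection on functions with spectrum in $\Sigma$.

The $k$-th Fourier coefficient of $\int u(t,x-vt,v)\,dv$ is $2\pi\hat u(t;k,kt)$. We therefore attach the time $t=\eta/k$ to the point $(k,\eta)\in\Sigma$. For $u=u(t,z,v)$ we define $Tu$, with spectrum in $\Sigma$, by
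\[
\widehat{Tu}(k,\eta)=2\pi\,\hat u(\eta/k;k,\eta).
\]
If $u$ does not depend on $t$, then $Tu=2\pi\Pi u$.

Our unknown is a function $w(z,v)$ with spectrum in $\Sigma$. It encodes the whole history of the potential through
\begin{equation}\label{psi}
\psi(t,x)=2\re\sum_{k\ge1}k\,\hat w(k,kt)e^{ikx},\qquad t>0 .
\end{equation}
With this choice, $\int_t^\infty H\,d\tau$ is the part of $W=w+\bar w$ with spectrum in $\{\eta/k>t\}$. If $F=F[w]$ solves (\ref{prof}), the Poisson equation is
\begin{equation}\label{main}
D^3w=TF[w].
\end{equation}

The terms of $F$ that are linear and quadratic in $w$ are
\[
F_1(t)=\int_t^\infty\{f_\infty,H(\tau)\}\,d\tau,\qquad F_2(t)=\int_t^\infty\{F_1(\tau),H(\tau)\}\,d\tau .
\]
The linearized operator $\cL w=D^3w-TF_1$ is real linear. With $(j,\theta)=(k-l,\eta-\xi)$ it is given by
\begin{equation}\label{Lform}
\widehat{\cL w}(k,\eta)=k^3\hat w(k,\eta)+2\pi\sum_{l\neq0}\int_{\xi/l>\eta/k}(j\eta-k\theta)\,\hat f_\infty(j,\theta)\,\hat W(l,\xi)\,d\xi .
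\end{equation}
For $l>0$ the domain of integration is $j\eta>k\theta$. When $|\theta|<t$ this means that $j>0$, or that $j=0$ and $\theta<0$. So $\cL$ is close to the differential operator
\begin{equation}\label{P}
P=D^3+\big(\sigma(v)+B(z,v)\big)D+a(v)A(z,v)D_v,
\end{equation}
where $a=\eps m$ and
\begin{gather*}
A=2\pi\sum_{j\ge1}jp_je^{ijz},\qquad B=2\pi i\sum_{j\ge1}(ap_j)'e^{ijz},\\
\sigma(v)=-2\pi\int_{-\infty}^0\theta\hat f_e(\theta)e^{i\theta v}d\theta=-\int\frac{f_e'(u)\,du}{u-v+i0}.
\end{gather*}

The difficulty can be seen in a formal model. Take $p=\cos z$, freeze $v$ and $\eta$, drop the first order terms and set $\Lambda=\eta a(v)$. Then $Pw=h$ becomes
\[
k^3w_k+\pi\Lambda w_{k-1}=h_k,\qquad w_0=0 .
\]
A source in the mode $k=1$ is amplified by a factor $\exp(c\Lambda^{1/3})$ before it reaches $k\sim\Lambda^{1/3}$. No finite number of derivatives can pay for this. However, if the equation for $k=1$ is discarded, one can solve the recurrence in both directions from $k\sim\Lambda^{1/3}$, with no exponential growth. Also, the sequence $w_k=(-\pi\Lambda)^k/k!^3$, once normalized, solves the homogeneous equation up to an exponentially small error. Sections \ref{inv} and \ref{pack} make these two observations rigorous.

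\section{\label{assump}Regularity assumptions on the final state and some consequences.}

\textbf{Assumptions (A):}
\begin{itemize}
\item $f_e$ is real, $\int f_e\,dv=1$ and $|\partial^jf_e|\le C\jb v^{-2}$ for $j\le N_0$. For $k\ge1$ the Landau function
\[
\Phi(u;k)=\int\frac{f_e'(v)}{v-u}\,dv-k^2,\qquad \im u>0,
\]
extended by continuity to $\im u\ge0$, has no zeros.
\item $0<m\le\min(1,C\jb v^{-3})$ and $|\partial^jm|\le Cm\jb{\log m}^j$ for $j\le N_0$. Gaussians and powers $\jb v^{-\alpha}$, $\alpha\ge3$, are admissible.
\item $p$ is real and has zero mean in $z$. Its derivatives of order at most $N_0$ are bounded, and it satisfies (\ref{dom}).
\end{itemize}

Since $k^2+\sigma(v)=-\overline{\Phi(v;k)}$, we have $|k^2+\sigma|\gtrsim k^2$. Condition (\ref{dom}) gives $|A_z-iA|\le|A|-c$ with $c>0$, and therefore
\begin{equation}\label{star}
|A|\sim1,\qquad \partial_z\arg A\ge c>0 .
\end{equation}
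It also shows that $e^{-iz}A$ extends holomorphically, and without zeros, to the unit disc in the variable $e^{iz}$. Hence for each $v$ there is exactly one point $z_*(v)\in\mathbb T$ at which $A$ is real and negative. The derivatives of $z_*$ are bounded. The assumption on $m$ gives, for $\lambda\ge2$,
\begin{equation}\label{lip}
a\jb{\log m}+|a'|\lesssim(a+\lambda^{-1})\log\lambda .
\end{equation}

We fix an integer $N$, large in terms of $s$. On $\Sigma$, with $t=\eta/k$, we define
\[
\omega=\omega_1+\omega_2,\qquad\omega_1=\jb t^{0.67N}k^{s-1/2},\qquad\omega_2=\jb t^{N}k^{-8N}.
\]
We write $\|h\|_\omega=\|\omega\hat h\|_{L^2(\Sigma)}$, and $X$ is the corresponding Hilbert space. Note that
\begin{equation}\label{mod}
\Big|\log\frac{\omega(k,\eta)}{\omega(l,\eta)}\Big|\le C\Big|\log\frac kl\Big|,\qquad \omega(k,\eta)\lesssim\omega(|l|,|\xi|)\jb{k-l,\eta-\xi}^C .
\end{equation}

The number $N_0$ is chosen last, large in terms of $N$. Implicit constants may depend on $N$ and on the constants in (A), but not on $\eps$. Exponents denoted by $C_s$ depend only on $s$. The letter $\lambda$ always denotes a large power of $2$.

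A function depending on $\lambda$ is \emph{negligible} if its $H^M$ norm is $O(\lambda^{-M})$. Here $M$ can be made as large as we need, in terms of $N$, by increasing $N_0$ and the order $J$ in Section \ref{pack}. When the function depends linearly on some datum, the bound is understood to be proportional to the norm of that datum.

\begin{lemma}\label{LemL}
We have $\|(\cL-D^3)w\|_{\omega/\jb t}\lesssim\|Dw\|_\omega$. Moreover $\cL=\Pi P+\mathcal E$, where the kernel of $\mathcal E$ is supported in $\{j\ne0,\ |\theta|\ge t\}$ and $\|\mathcal Ew\|_\omega\lesssim\eps\|Dw\|_\omega$.
\end{lemma}

\begin{proof}
The first bound follows from (\ref{Lform}), (\ref{mod}), Young's inequality and $|j\eta-k\theta|\le k\jb t(|j|+|\theta|)$.

For $l>0$, the kernels of $\cL$ and $\Pi P$ differ only where $j\ne0$ and $j\eta-k\theta$ does not have the sign of $j$. This forces $|\theta|\ge t$. For $l<0$ we have $j\neq0$ and $\theta>\eta\ge t$. In both cases $|j\eta-k\theta|\le2k|j||\theta|$ and $|\hat f_\infty(j,\theta)|\lesssim\eps\jb{j,\theta}^{-N_0}$. Young's inequality gives the second bound.
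\end{proof}

For $\psi$ as in (\ref{psi}), set
\[
\cW[w](t)=\int_t^\infty\jb\tau^{s+2}\|\psi(\tau)\|_{H^{s+2}}\,d\tau .
\]

\begin{lemma}\label{LemT}
If $\cW(0)\le1$, then (\ref{prof}) has a unique solution, and
\[
|F_1|_{s+1}\lesssim\cW,\qquad|F-f_\infty-F_1|_s\lesssim\cW^2,\qquad|F-f_\infty-F_1-F_2|_0\lesssim\cW^3 .
\]
The bilinear form associated with $F_2$ satisfies $|F_2[w,w']|_1\lesssim|f_\infty|_3\,\cW[w]\,\cW[w']$. Finally,
\begin{equation}\label{trace}
\|Tu\|_{\omega_1}^2\lesssim\int_0^\infty\jb t^{1.34N}|u(t)|_s^2\,dt,\qquad\|Tu\|_{\omega_2}^2\lesssim\int_0^\infty\jb t^{2N}|u(t)|_0^2\,dt .
\end{equation}
\end{lemma}

\begin{proof}
The derivatives of $H$ of order at most $s+2$ in $L^\infty_vL^2_z$, and those of order at most $s+1$ in $L^\infty$, are bounded by $C\jb t^{s+2}\|\psi\|_{H^{s+2}}$. So the characteristics can be integrated up to $t=\infty$, and the bounds on $F_1$ and $F_2$ follow from Leibniz' rule.

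The two remainders solve $r_t+\{r,H\}=-\{F_i,H\}$ with $r(\infty)=0$, for $i=1$ and $i=2$ respectively. The usual energy estimate for transport equations gives their bounds.

The $H^j$ norm of $\int u(t,x-vt,v)\,dv$ is at most $C|u(t)|_j$. Changing variables $\eta=kt$ gives (\ref{trace}).
\end{proof}

\section{\label{inv}Solution of the linearized problem up to one Fourier mode.}

For a sequence $b=(b_\lambda(v))_{\lambda\ge1/\eps}$ we write $\|b\|^2=\sum\lambda^{2N}\|b_\lambda\|_{L^2}^2$. The main result of this section is the following.

\begin{proposition}\label{Linear}
There are constants $\Lambda_1$ and $C_1$ with the following property. For each $\Lambda_0\ge\Lambda_1$ and all small $\eps$, there are linear maps $h\mapsto w$ and $h\mapsto b$, defined on $X$, such that:
\begin{enumerate}
\item[(i)] $\|Dw\|_\omega\le C(\Lambda_0)\|h\|_\omega$ and $\|\cL w-e^{iz}\sum b_\lambda-h\|_\omega\le o(1)\|h\|_\omega$ as $\eps\to0$.
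\item[(ii)] $\|b\|\le C_1\|h\|_\omega$. If $h$ has no mode $k=1$, then $\|b\|\le C_1\Lambda_0^{-1}\|h\|_\omega$.
\item[(iii)] $b_\lambda$ has spectrum in $[\lambda/4,4\lambda]$ and is negligible on $\{\lambda a(v)\le1\}$.
\end{enumerate}
\end{proposition}

We first freeze $v$ and $\eta$. In the next lemma, functions depend only on $z$ and have modes $k\ge1$. The weight $\omega(k)$ is any weight with the first property in (\ref{mod}), and the constants are uniform in $y\in\mathbb R$.

\begin{lemma}\label{frozen}
Let $P_\Lambda=D^3+\sigma(y)D+\Lambda A(z,y)$.
\begin{enumerate}
\item[(i)] If $0\le\Lambda\le\Lambda_0$, then $\|D^3P_\Lambda^{-1}h\|_\omega\le C(\Lambda_0)\|h\|_\omega$.
\item[(ii)] If $\Lambda\ge\Lambda_1$, with $\Lambda_1$ large, there is a linear map $h\mapsto(w,c)$ such that
\[
P_\Lambda w=h+ce^{iz},\qquad\|k^{-1/2}(k^3+\Lambda)w\|_\omega\le C\|h\|_\omega,\qquad c=(1+\sigma)w_1-h_1 .
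\]
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix of $P_\Lambda$ is triangular, with diagonal entries of modulus $\gtrsim k^3$. In case (i), $\Lambda A$ is a small perturbation of the diagonal outside a finite block. This proves (i).

For (ii), let $\Pi_+$ be the projection on $k\ge1$, and set
\[
P^*=D^3+\bar\sigma D+\Lambda\Pi_+\bar A,\qquad\varpi=k^{1/2}(k^3+\Lambda)^{-1}\omega^{-1}.
\]
We claim that
\begin{equation}\label{dual}
\|\varpi k^{-1/2}(k^3+\Lambda)u\|\lesssim\|\varpi P^*u\|
\end{equation}
for all trigonometric polynomials $u$ with modes $k\ge2$. By duality, (\ref{dual}) gives a $w$ with the stated bound that satisfies the equations with $k\ge2$. We take the solution of least norm, which is linear in $h$ and measurable in the parameters. The equation with $k=1$ then defines $c$.

Let $k_*=\Lambda^{1/3}$. The left side of (\ref{dual}) dominates $\Lambda^{5/6}\|\varpi u\|$ and $\Lambda^{1/2}\|\varpi Du\|$. For large $\Lambda$ we may therefore drop $\bar\sigma D$, as well as any error of size $O(\Lambda^{2/3}\|\varpi u\|)$. The commutator of $\Lambda\bar A$ with a smooth cutoff in $k/k_*$ is such an error. It thus suffices to treat three cases, in which $\delta>0$ is a small constant.

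\emph{The modes of $u$ satisfy $k\ge k_*/\delta$.} Then $D^3$ dominates $\Lambda\bar A$, and (\ref{dual}) is clear.

\emph{The modes satisfy $2\le k\le2\delta k_*$.} The function $e^{iz}\bar A$ and its reciprocal are smooth and have only modes $\le0$. Hence $\Pi_+(e^{iz}\bar A)^{-1}\Pi_+\bar Au=e^{-iz}u$, and so $\|\varpi u\|\lesssim\|\varpi\Pi_+\bar Au\|$. The term $\Lambda\Pi_+\bar A$ then dominates $D^3$, and (\ref{dual}) follows.

\emph{The modes satisfy $\delta k_*\le k\le2k_*/\delta$.} Up to errors of the admitted size, we may commute $\varpi$ with $\bar A$ and drop $\Pi_+$. So we may take $\varpi=1$. Let $\mathsf p=(D/k_*)^3+A$. Then
\[
\|\mathsf p^*u\|^2\ge\jb{[\mathsf p,\mathsf p^*]u,u}\ge-\frac6{k_*}\re\jb{(\im A_z)(D/k_*)^2u,u}-\frac C{k_*^2}\|u\|^2 .
\]
Where $\zeta^3+A=0$ with $\zeta>0$, (\ref{star}) gives $\im A_z=-|A|\,\partial_z\arg A\le-c$. So for a large constant $K$ the symbol
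\[
K|\zeta^3+A|^2-6\zeta^2\im A_z
\]
is bounded below by a positive constant for $\delta/2\le\zeta\le3/\delta$. Add $Kk_*^{-1}\|\mathsf p^*u\|^2$ to both sides of the previous inequality. The semiclassical G\aa rding inequality, with parameter $1/k_*$ (cf. \cite{Zw}), yields $\|\mathsf p^*u\|^2\gtrsim k_*^{-1}\|u\|^2$. That is, $\|P^*u\|\gtrsim k_*^{5/2}\|u\|$, which is (\ref{dual}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{Linear}]
By Lemma \ref{LemL} we may replace $\cL$ by $\Pi P$. Split $h=h_0+\sum_{\lambda\ge\eps^{-1/2}}h_\lambda$, where $h_\lambda$ has spectrum in $\lambda/2\le\eta\le2\lambda$ and $h_0$ has spectrum in $\eta\lesssim\eps^{-1/2}$.

\emph{Low frequencies.} Set $w_0=\Pi(D^3+\sigma D)^{-1}h_0$. By the stability assumption, $\sigma$ and $(k^2+\sigma)^{-1}$ are bounded and holomorphic in $\im v<0$. Their spectra therefore lie in $\theta\le0$. It follows that $\Pi(D^3+\sigma D)w_0=h_0$ and that $w_0$ has spectrum in $\eta\lesssim\eps^{-1/2}$. Since $\sigma/(k^2+\sigma)$ is bounded in $H^{N_0-2}$, we have $\|D^3w_0\|_\omega\lesssim\|h\|_\omega$. The other terms of $P$ contribute $O(\eps^{1/2})\|h\|_\omega$.

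\emph{High frequencies.} Fix a Schwartz function $\beta$ with $\|\beta\|_{L^2}=1$ and spectrum in $[-1,1]$. Set
\[
\beta_{y,\xi}(v)=e^{i\xi v}\lambda^{1/4}\beta\big(\lambda^{1/2}(v-y)\big),\qquad h_{y,\xi}(z)=\int h_\lambda\bar\beta_{y,\xi}\,dv .
\]
Then $h_\lambda=(2\pi)^{-1}\iint h_{y,\xi}\beta_{y,\xi}\,dy\,d\xi$, the map $h_\lambda\mapsto h_{y,\xi}$ is a multiple of an isometry, and $h_{y,\xi}=0$ unless $\lambda/3\le\xi\le3\lambda$.

Apply Lemma \ref{frozen} to $h_{y,\xi}$, with $\Lambda=\xi a(y)$ and the weight $\omega(k,\lambda)$. Use part (i), with $c=0$, if $\Lambda\le\Lambda_0$, and part (ii) otherwise. Call the result $(w_{y,\xi},c_{y,\xi})$, and define
\[
w_\lambda=\frac1{2\pi}\iint w_{y,\xi}\beta_{y,\xi}\,dy\,d\xi,\qquad b_\lambda=\frac1{2\pi}\iint c_{y,\xi}\beta_{y,\xi}\,dy\,d\xi,\qquad w=w_0+\sum w_\lambda .
\]
Both $w_\lambda$ and $b_\lambda$ have $v$-spectrum in $[\lambda/4,4\lambda]$. With the weight $\omega(k,\lambda)$,
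\begin{equation}\label{loc}
\|Dw_{y,\xi}\|+\lambda^{-1/6}(1+\lambda a(y))\|w_{y,\xi}\|\le C(\Lambda_0)\|h_{y,\xi}\| .
\end{equation}
This gives the bound on $Dw$.

Where $c_{y,\xi}\ne0$, Lemma \ref{frozen}(ii) shows that the first mode of $w_{y,\xi}$ is at most $C\Lambda_0^{-1}\omega(1,\lambda)^{-1}\|h_{y,\xi}\|$. The formula for $c$ then gives (ii), since $\omega(1,\lambda)\sim\lambda^N$.

We may assume $\Lambda_1\ge12$. Then $c_{y,\xi}\neq0$ implies $\lambda a(y)\ge4$, so $b_\lambda=0$ for $\lambda<1/\eps$. By (\ref{lip}), such points $y$ are at distance $\gtrsim1/\log\lambda$ from $\{\lambda a\le1\}$. The decay of $\beta$ gives (iii).

It remains to estimate $Pw_\lambda-h_\lambda-e^{iz}b_\lambda$. It is the superposition of the functions
\begin{multline*}
\big(\sigma(v)-\sigma(y)+B\big)Dw_{y,\xi}\,\beta_{y,\xi}+\big((aA)(z,v)-(aA)(z,y)\big)\xi w_{y,\xi}\,\beta_{y,\xi}\\
+(aA)(z,v)\,w_{y,\xi}\,(D_v-\xi)\beta_{y,\xi}.
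\end{multline*}
For any operator valued kernel $K$, the Cauchy-Schwarz inequality and Plancherel's theorem give
\[
\Big\|\iint K(v,y)u_{y,\xi}e^{i\xi v}d\xi\,dy\Big\|_{L^2_v}\lesssim\sup_v\|K(v,\cdot)\|_{L^2_y}\|u\|_{L^2_{y,\xi}} .
\]
The region $|v-y|\ge\lambda^{-1/4}$ is harmless because $\beta$ decays rapidly. In the complementary region, (\ref{lip}) gives
\[
\lambda a(v)\lesssim1+\lambda a(y),\qquad\lambda\big\|(aA)(\cdot,v)-(aA)(\cdot,y)\big\|\lesssim(1+\lambda a(y))|v-y|\log\lambda .
\]
By (\ref{loc}), the three terms have norms at most $C(\Lambda_0)\|h_\lambda\|_\omega$ times $\eps+\lambda^{-1/2}$, $\lambda^{-1/3}\log\lambda$ and $\lambda^{-1/3}$, respectively.

The weights $\omega(k,\lambda)$ and $\omega(k,\eta)$ are comparable for $\lambda/8\le\eta\le8\lambda$. The part of the error outside this range involves only frequencies $|\theta|\ge\lambda/8$ of the coefficients of $P$. By (\ref{mod}) its norm is at most $C(\Lambda_0)\lambda^{-1}\|h_\lambda\|_\omega$. Summing over $\lambda\ge\eps^{-1/2}$ by almost orthogonality, we obtain (i).
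\end{proof}

\section{\label{pack}Construction of the wave packets.}

For $\lambda\ge1/\eps$ we set
\[
\Omega=\lambda^{8/5},\qquad\kappa(v)=(\Omega a(v))^{1/3},
\]
and we work in the region $\{\lambda a(v)\ge1/4\}$. There each $v$-derivative of a power of $a$ costs a factor $O(\log\lambda)$, and
\begin{equation}\label{scales}
\lambda^{1/5}\lesssim\kappa\le\lambda^{8/15},\qquad\frac{\lambda a}{\kappa^2}=\frac{\lambda\kappa}\Omega\le\lambda^{-1/15}.
\end{equation}
Define the phase
\[
\varphi(z,v)=\int_{z_*(v)}^z(-A(z',v))^{1/3}dz',
\]
with the cube root that is positive at $z_*$. By (\ref{star}), $\im\varphi_{zz}(z_*)\ge c$. Hence, for a fixed small $r_0$ and $|z-z_*|\le r_0$, we have $\re\varphi_z\ge c$ and $\im\varphi\sim(z-z_*)^2$.

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1/4]$ and $\chi=1$ on $[1/2,\infty)$. Fix $\vartheta\in[1,2]$ and let $\nu=0.49N$. We use two amplitudes, a carrier and a modulation:
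\begin{equation}\label{amp}
\alpha^0=\vartheta\lambda^{-\nu}\chi(\lambda a),\qquad\alpha^1=\frac{\lambda^\nu e^{iz_*}\chi(\lambda a/2)}{2\pi\vartheta\,\gamma}\,b_\lambda,\qquad\gamma(v)=\frac{3\Omega\kappa^{3/2}}{4\pi^{3/2}(\im\varphi_{zz}(z_*))^{1/2}} .
\end{equation}
Here $b_\lambda$ is any function in $L^2$ with spectrum in $[\lambda/4,4\lambda]$.

\begin{lemma}\label{WKB}
For $\alpha\in\{\alpha^0,\alpha^1\}$ there is a function $\tilde U=e^{i\Omega v+i\kappa\varphi}q$, supported in $|z-z_*|\le r_0$, such that $P\tilde U$ is negligible. It has the form
\[
q=\chi_0(z-z_*)\sum_{j\le J}c_j(z,v)(\lambda^{-1}\partial_v)^j\alpha ,
\]
where $\chi_0$ is a cutoff equal to $1$ near $0$. The functions $c_0-1/\varphi_z$ and $c_j$, $j\ge1$, are $O(\lambda^{-1/20})$ together with their derivatives. Let $U$ be the part of $\tilde U$ with spectrum in
\[
\mathcal K_\lambda=\{\lambda^{0.199}\le k\le\lambda^{0.535},\ |\eta-\Omega|\le\lambda^{1.001}\}.
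\]
Then $U-\tilde U$ and $\cL U$ are negligible.
\end{lemma}

\begin{proof}
Since $\Omega aA=-\kappa^3\varphi_z^3$, the terms of order $\kappa^3$ cancel, and
\[
e^{-i\Omega v-i\kappa\varphi}P\big(e^{i\Omega v+i\kappa\varphi}q\big)=\kappa^2\big(3\varphi_zD(\varphi_zq)+\mathcal Rq\big).
\]
Here $\mathcal R$ is a differential operator in $D$ and $\lambda^{-1}D_v$. The coefficient of $\lambda^{-1}D_v$ is $\lambda aA/\kappa^2$, and the other coefficients are $O(\kappa^{-1}\log\lambda)$. By (\ref{scales}), all of them are $O(\lambda^{-1/20})$ together with their derivatives.

Let $q_0=\alpha/\varphi_z$, and define $q_{j+1}$ by integrating
\[
3\varphi_zD(\varphi_zq_{j+1})=-\mathcal Rq_j,\qquad q_{j+1}(z_*,v)=0 .
\]
Take $q=\chi_0\sum_{j\le J}q_j$. The residual consists of $\kappa^2\mathcal Rq_J$, which gains a factor $\lambda^{2-J/20}$, and of terms with derivatives of $\chi_0$, which gain $e^{-c\kappa}$. It is negligible for large $J$.

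Each $v$-derivative of $e^{-i\Omega v}\tilde U$ costs at most $C\lambda$, and each $z$-derivative costs at most $C\lambda^{8/15}$. For $k\le\lambda^{0.199}$ we have $|\kappa\varphi_z-k|\gtrsim\kappa+|k|$, so we can integrate by parts in $z$. These facts show that $U-\tilde U$ is negligible.

Finally, the kernel of $\mathcal E$ connects $\pm\mathcal K_\lambda$ to $\Sigma$ only if $\jb{j,\theta}\ge\lambda^{1/2}$. So $\mathcal EU$ is negligible, and hence so is $\cL U$.
\end{proof}

We denote by $U^0_\lambda$ and $U^1_\lambda$ the packets $U$ with amplitudes $\alpha^0$ and $\alpha^1$. By (\ref{psi}), their potentials are supported in
\begin{equation}\label{window}
\lambda^{1.06}\le t\le\lambda^{1.41}.
\end{equation}

We now compute the trace that the packets leave. Let $U$ and $U'$ have spectrum in $\mathcal K_\lambda$, and abbreviate $f=f_\infty$. For $t<\lambda^{1.06}$, the part of $F_2(t)$ that is bilinear in $U$ and $\bar U'$ does not depend on $t$. We claim that it equals
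\begin{equation}\label{Q}
Q(U,U')=\tfrac12\{\{f,U\},\bar U'\}+\tfrac12\{\{f,\bar U'\},U\}+\tfrac12\{f,\mathcal S\{U,\bar U'\}\}.
\end{equation}
Here $\mathcal S$ is the Fourier multiplier equal to $-\operatorname{sgn}j$ for $j\ne0$, and to $\operatorname{sgn}\theta$ for $j=0$.

Indeed, consider a frequency $(l,\xi)$ of $U$ and a frequency $(l',\xi')$ of $U'$. In $F_2$, the one with the later time stands in the inner bracket. By the Jacobi identity, their contribution is the symmetrized double bracket plus $\frac12\operatorname{sgn}(\xi/l-\xi'/l')\{f,\{U,\bar U'\}\}$. With $(j,\theta)=(l-l',\xi-\xi')$, this sign is that of $\theta l'-j\xi'$. On $\mathcal K_\lambda$ we have $|\theta l'|<\xi'$, and (\ref{Q}) follows.

\begin{lemma}\label{deposit}
Let $b^\sharp=\sum_{j\le J+2}|(\lambda^{-1}\partial_v)^jb_\lambda|$. Up to a negligible function, $Q(U^1_\lambda,U^0_\lambda)$ equals a function $\sum Q_k(v)e^{ikz}$ such that
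\[
|2\pi Q_1-\chi(\lambda a/2)b_\lambda|\lesssim\lambda^{-1/20}b^\sharp,\qquad|Q_k|\lesssim k^3b^\sharp\quad(k\ge1).
\]
Up to a negligible function, its spectrum lies in $\{|k|\le\lambda^{2/3},\ \lambda/8\le\eta\le8\lambda\}$.
\end{lemma}

\begin{proof}
We may replace the packets by the functions $\tilde U$ of Lemma \ref{WKB}. We write them as $U=e^{i\Omega v}u$ and $U'=e^{i\Omega v}u'$, with $u=e^{i\kappa\varphi}q$ and $u'=e^{i\kappa\varphi}q'$.

Every product in (\ref{Q}) is a finite sum of derivatives of $b_\lambda$, multiplied by functions for which any derivative costs at most $\lambda^{3/5}$. This proves the statement on the spectrum. It also shows that $\mathcal S$ may be replaced by $1$ on the mode $j=0$.

Let $S=U_z\bar U'_v+U_v\bar U'_z$. The first two terms in (\ref{Q}) add up to
\begin{equation}\label{div}
\partial_z(f_zU_v\bar U'_v)-\tfrac12\partial_z(f_vS)-\tfrac12\partial_v(f_zS)+\partial_v(f_vU_z\bar U'_z).
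\end{equation}
Let $\cG=e^{-2\kappa\im\varphi}$. We measure all terms in units of $b^\sharp/\gamma$, which is the size of $\alpha^1\alpha^0$. Then
\[
U_v\bar U_v'=\Omega^2\cG\big(q\bar q'+O(\lambda/\Omega)\big),\qquad S=O(\Omega\kappa)\cG,\qquad U_z\bar U'_z=O(\kappa^2)\cG .
\]
The $O(\cdot)$ factors keep their size under $\partial_z$, and $\partial_v$ costs at most $C\lambda$. Laplace's method gives
\[
\int\cG\,dz=\Big(\frac\pi{\kappa\im\varphi_{zz}(z_*)}\Big)^{1/2}\big(1+O(\kappa^{-1/2})\big),\qquad\int|z-z_*|\,\cG\,dz\lesssim\kappa^{-1}.
\]
The factor $f_z$ vanishes at $z_*$, and we must take this cancellation into account. Since $f_z=-a\im A/\pi=a\im(\varphi_z^3)/\pi$, we have the identity
\begin{equation}\label{key}
f_z\cG=-\frac{a\,n}{2\pi\kappa}\,\partial_z\cG,\qquad n=3(\re\varphi_z)^2-(\im\varphi_z)^2 .
\end{equation}
The quotient $n/|\varphi_z|^2$ equals $3+O((z-z_*)^2)$.

Use (\ref{key}) and integrate by parts twice. The $k$-th Fourier coefficient of the first term of (\ref{div}) becomes
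\[
\frac{ik\,\Omega^2a}{4\pi^2\kappa}\int\partial_z\Big(e^{-ikz}n\big(q\bar q'+O(\lambda/\Omega)\big)\Big)\cG\,dz=k^2e^{-ikz_*}\gamma\,\alpha^1\alpha^0+O\big(k^3\lambda^{-1/20}b^\sharp\big).
\]
Here we used $\Omega^2a/\kappa=\Omega\kappa^2$ and Lemma \ref{WKB}. By (\ref{amp}), $2\pi e^{-iz_*}\gamma\alpha^1\alpha^0=\chi(\lambda a/2)b_\lambda$.

It remains to compare the other terms with $\gamma\sim\Omega\kappa^{3/2}$. In the third term of (\ref{div}) we use (\ref{key}) and integrate by parts in $z$ before differentiating in $v$. The last three terms of (\ref{div}) then have $k$-th coefficients of relative size $k\kappa^{-1}$, $k\lambda a/\kappa^2$ and $\lambda/\Omega$, respectively.

Finally, $\{U,\bar U'\}=-i\Omega\,\partial_z(u\bar u')+\{u,\bar u'\}$. Its $j$-th coefficient is $O(\jb j\Omega\kappa^{-1/2})$, because $\kappa\lambda\le\Omega$. Since $f_z=O(a)$ and $f_v=O(1)$, the last term of (\ref{Q}) has relative size $k^2(\lambda a+1)/\kappa^2$. By (\ref{scales}), all these ratios are $O(k^2\lambda^{-1/15})$.
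\end{proof}

We define the linear operator
\[
\cC b=2\pi\sum_{\lambda\ge1/\eps}\Pi Q(U^1_\lambda,U^0_\lambda).
\]
It supplies exactly the directions that were missing in Proposition \ref{Linear}.

\begin{proposition}\label{right}
For small $\eps$ there is a real linear map $h\mapsto(w',b)$ on $X$, with $b_\lambda$ having spectrum in $[\lambda/4,4\lambda]$, such that
\[
\cL w'-\cC b=h,\qquad\|D^3w'\|_{\omega/\jb t}+\|b\|\lesssim\|h\|_\omega .
\]
Moreover $\|\cC b\|_{\omega_1}\lesssim\eps^2\|b\|$.
\end{proposition}

\begin{proof}
For $k\le\lambda^{2/3}$ and $\eta\sim\lambda$ we have $\omega\lesssim\lambda^Nk^{-10}$ and $\omega_1\lesssim\lambda^{0.67N}k^{-10}$. Also $\|b^\sharp\|_{L^2}\lesssim\|b_\lambda\|_{L^2}$. By Lemma \ref{deposit}, $\|\cC b\|_\omega\le C_2\|b\|$, with $C_2$ independent of $\Lambda_0$. Since $\lambda\ge1/\eps$, we also get the bound on $\|\cC b\|_{\omega_1}$.

Let $(w,b)$ be given by Proposition \ref{Linear}, and let $Kh$ be the part of $\cC b$ with $k\ge2$. By Lemma \ref{deposit} and Proposition \ref{Linear}(iii), the first mode of $\cC b$ is $e^{iz}\sum b_\lambda+o(1)\|h\|_\omega$. Hence
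\[
\cL w-\cC b=(I-K+o(1))h .
\]
We have $\|K\|\le C_1C_2$. Since $Kh$ has no first mode, Proposition \ref{Linear}(ii) gives $\|K^2\|\le(C_1C_2)^2/\Lambda_0$. Fix $\Lambda_0$ so that this is at most $1/2$. Then $I-K+o(1)$ is invertible for small $\eps$.

Composing with its inverse, we obtain $(w',b)$ with $\|Dw'\|_\omega+\|b\|\lesssim\|h\|_\omega$. The bound on $D^3w'$ follows from the equation and Lemma \ref{LemL}.
\end{proof}

\section{\label{nonlin}Nonlinear problem: existence and nonuniqueness.}

\begin{theorem}\label{Texist}
For every integer $s\ge3$ there is an $N_0$ with the following property. Suppose that $f_e$, $m$ and $p$ satisfy Assumptions (A). Then there are $\eps_0,C>0$, depending only on $s$ and on the constants in (A), such that for $0<\eps\le\eps_0$ the system (\ref{VP}) has a family of classical solutions $f^\vartheta$, $\vartheta\in[1,2]$, defined for $t\ge0$ and satisfying (\ref{decay}) with $f_\infty=f_e+\eps mp$. Their initial data are pairwise distinct. If $f_\infty\ge0$, then $f^\vartheta\ge0$.
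\end{theorem}

\begin{corollary}\label{cor}
Let $d\ge1$ and $s\ge3$. Every $H^s$ neighbourhood of the Maxwellian on $\mathbb T^d\times\mathbb R^d$ contains uncountably many nonnegative initial data whose solutions are Landau damped and have one and the same analytic final state.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{Texist}]
Fix $\vartheta$. Since $\|Tf_\infty\|_\omega\lesssim\eps$, we can choose $C_0$ so that $\|Tf_\infty\|_\omega\le C_0\eps/2$. Let $\mathcal B$ be the closed ball of radius $C_0\eps$ in $X$. For $h\in\mathcal B$, take $(w',b)$ from Proposition \ref{right} and set
\[
w=U+w',\qquad U=\sum_{\lambda\ge1/\eps}U_\lambda,\qquad U_\lambda=U^0_\lambda+U^1_\lambda .
\]
Define $\mathcal N(h)=h+TF[w]-D^3w$. A fixed point of $\mathcal N$ solves (\ref{main}). Since $\cL w'-\cC b=h$,
\begin{equation}\label{N}
\mathcal N(h)=Tf_\infty-\cL U-\cC b+T(F-f_\infty-F_1).
\end{equation}
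We show that the last three terms add up to $O(\eps^2)$ in $X$.

\emph{Size of the fields.} The region $\{\lambda a\ge1/4\}$ has measure $O(\lambda)$. Hence
\begin{equation}\label{sizes}
\|U^0_\lambda\|_{L^2}\lesssim\lambda^{-0.49N+1},\qquad\|U^1_\lambda\|_{L^2}\lesssim\lambda^{-0.51N}.
\end{equation}
The spectra lie in $\mathcal K_\lambda$, so each derivative costs a fixed power of $\lambda$. We use (\ref{window}), $\lambda\ge1/\eps$ and $0.49>1.41\times0.34$. For $w'$ we use the $\omega_1$ part of the norm. For large $N$ this gives
\begin{equation}\label{W}
\cW[U](t)\lesssim\eps\jb t^{-0.34N},\qquad\cW[w'](t)\lesssim\eps\jb t^{-0.67N+C_s}.
\end{equation}
In particular Lemma \ref{LemT} applies. By Lemma \ref{WKB}, $\|\cL U\|_\omega\lesssim\eps^2$.

\emph{The weight $\omega_1$.} By Lemma \ref{LemT}, $|F-f_\infty-F_1|_s\lesssim\eps^2\jb t^{-0.68N}$. By (\ref{trace}), the last term in (\ref{N}) is $O(\eps^2)$ in this norm. So is $\cC b$, by Proposition \ref{right}.

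\emph{The weight $\omega_2$.} By Lemma \ref{LemT} and (\ref{W}), the cubic remainder and all terms of $F_2$ that contain $w'$ are $O(\eps^2\jb t^{-1.01N+C_s})$ in the norm $|\cdot|_0$. By (\ref{trace}) they contribute $O(\eps^2)$. It remains to prove
\begin{equation}\label{last}
\|TF_2[U,U]-\cC b\|_{\omega_2}\lesssim\eps^2 .
\end{equation}

Consider a term of $F_2[U,U]$ that is bilinear in one of $U_\lambda,\bar U_\lambda$ and one of $U_{\lambda'},\bar U_{\lambda'}$, where $\lambda'\le\lambda$. It vanishes for $t>\lambda^{1.41}$, and its norm $|\cdot|_0$ is $O(\lambda^{-\nu+C_s})$. If we truncate $f_\infty$ smoothly to $|\theta|\le\lambda$, the term changes by $O(\lambda^{-M})$, with $M$ as large as we need. After the truncation, its $v$-spectrum lies within $3\lambda^{1.001}$ of $\pm\lambda^{8/5}\pm\lambda'^{8/5}$.

Suppose first that these two frequencies do not cancel. Then the term contributes to $T$ only where $kt\ge\lambda^{8/5}/2$ and $t\le\lambda^{1.41}$. There $k\ge\lambda^{0.19}/2$, so $k^{1/2}\omega_2\lesssim1$. The sum of all such terms is $O(\eps^2)$.

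The frequencies cancel only for the terms that are bilinear in $U_\lambda$ and $\bar U_\lambda$. These contribute to $T$ only at times $t\le3\lambda^{1.001}$, which precede the window (\ref{window}). Up to the truncation error, their contribution is therefore
\[
2\pi\Pi\big(Q(U^1_\lambda,U^0_\lambda)+Q(U^0_\lambda,U^1_\lambda)+Q(U^1_\lambda,U^1_\lambda)+Q(U^0_\lambda,U^0_\lambda)\big).
\]
We examine the four terms in turn.
\begin{itemize}
\item The first terms add up to $\cC b$.
\item The second is the complex conjugate of the first. By Lemma \ref{deposit}, its projection $\Pi$ is negligible.
\item The third has size $\lambda^{-1.02N+C_s}$, by (\ref{sizes}). Up to a negligible part, $\omega_2\lesssim\lambda^{1.001N}$ on its spectrum.
\item The fourth has size $\lambda^{-0.98N+C_s}$. The carrier does not involve $b_\lambda$, so each $v$-derivative of $e^{-i\Omega v}\tilde U^0_\lambda$ costs at most $\lambda^{3/5}$. Up to a negligible part, this term has spectrum in $|\eta|\le\lambda^{0.61}$, where $\omega_2\lesssim\lambda^{0.61N}$.
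\end{itemize}
Summing over $\lambda\ge1/\eps$ gives (\ref{last}). Hence $\mathcal N(\mathcal B)\subset\mathcal B$ for small $\eps$.

\emph{The fixed point.} Suppose that $h_n\to h$ weakly in $\mathcal B$. The map $h\mapsto w$ is affine and bounded, so the potentials converge weakly in $L^2_tH^{s+2}_x$, with the uniform bounds (\ref{W}). The characteristics from $t$ to $\infty$ then converge pointwise. Hence $F_n(t)\to F(t)$ in $L^1$, by dominated convergence. The Fourier transforms of $\mathcal N(h_n)$ therefore converge to that of $\mathcal N(h)$ in the sense of distributions. Being bounded in $X$, the $\mathcal N(h_n)$ converge weakly. The ball $\mathcal B$ is convex, weakly compact and weakly metrizable, so the Schauder-Tychonoff theorem gives a fixed point.

For this fixed point, $-\psi_{xx}=\rho-1$ for almost every $t$. The modes $k\ge1$ are (\ref{main}), the modes $k\le-1$ are their conjugates, and the mean of $\rho$ is $1$ because the flow preserves measure. Since $\rho$ is continuous in time, $\psi$ has a continuous representative, and $f(t,x,v)=F(t,x-vt,v)$ is a classical solution of (\ref{VP}).

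By Lemma \ref{LemT} and (\ref{W}), $|F(t)-f_\infty|_s\lesssim\eps\jb t^{-0.34N}$. The density of $\eps m(v)p(x-vt,v)$ is $O(\eps\jb t^{-s})$ in $H^s$. Together these bounds give (\ref{decay}). Since $F$ is transported from $f_\infty$, nonnegativity is preserved.

\emph{The solutions are distinct.} The sets $\mathcal K_\lambda$ are disjoint. On $\mathcal K_\lambda$ we have $t\ge\lambda^{1.06}$, so the part of $w'$ with spectrum there is $O(\lambda^{-0.7N})$ in $L^2$. By (\ref{sizes}), the part of $w$ with spectrum in $\mathcal K_\lambda$ is
\[
U^0_\lambda+O(\lambda^{-0.51N}).
\]
Now $U^0_\lambda$ is $\vartheta$ times a function that does not depend on $\vartheta$. By Lemma \ref{WKB}, the $L^2$ norm of this function is at least $\lambda^{-0.49N-1}$ for large $\lambda$. Letting $\lambda\to\infty$, we see that $w$, and hence the electric field, determines $\vartheta$. Solutions of the Cauchy problem with bounded density are unique (cf. \cite{Loeper}), so the initial data are distinct.
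\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The Maxwellian $M$ is linearly stable. For $d=1$, apply Theorem \ref{Texist} with $f_e=m=M$ and $p=\cos z$. At $t=0$, (\ref{decay}) shows that $|f^\vartheta(0)-M|_s\le C\eps$. For $d\ge2$, take $f^\vartheta(t,x_1,v_1)M(v_2)\cdots M(v_d)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bed} J. Bedrossian, Nonlinear echoes and Landau damping with insufficient regularity. Tunis. J. Math. 3, 121-205, (2021).

\bibitem{BMM} J. Bedrossian, N. Masmoudi, C. Mouhot, Landau damping: paraproducts and Gevrey regularity. Ann. PDE 2, (2016).

\bibitem{BCGIR} D. Benedetto, E. Caglioti, A. Gagnebin, M. Iacobelli, S. Rossi, Scattering problem for Vlasov-type equations on the $d$-dimensional torus with Gevrey data. arXiv:2405.10182.

\bibitem{CM} E. Caglioti, C. Maffei, Time asymptotics for solutions of Vlasov-Poisson equation in a circle. J. Stat. Phys. 92, 301-323, (1998).

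\bibitem{Coron} J.-M. Coron, Control and Nonlinearity. American Mathematical Society, (2007).

\bibitem{DS} C. De Lellis, L. Sz\'ekelyhidi, The Euler equations as a differential inclusion. Ann. of Math. 170, 1417-1436, (2009).

\bibitem{DSZ} N. Dencker, J. Sj\"ostrand, M. Zworski, Pseudospectra of semiclassical (pseudo-)differential operators. Comm. Pure Appl. Math. 57, 384-415, (2004).

\bibitem{GNR} E. Grenier, T. Nguyen, I. Rodnianski, Landau damping for analytic and Gevrey data. Math. Res. Lett. 28, (2021).

\bibitem{GNR2} E. Grenier, T. Nguyen, I. Rodnianski, Plasma echoes near stable Penrose data. SIAM J. Math. Anal. 54, (2022).

\bibitem{Hor} L. H\"ormander, Differential equations without solutions. Math. Ann. 140, 169-173, (1960).

\bibitem{HV} H. J. Hwang, J. J. L. Vel\'azquez, On the existence of exponentially decreasing solutions of the nonlinear Landau damping problem. Indiana Univ. Math. J. 58, 2623-2660, (2009).

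\bibitem{IPWW} A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, Nonlinear Landau damping and wave operators in sharp Gevrey spaces. arXiv:2405.04473.

\bibitem{Landau} L. Landau, On the vibrations of the electronic plasma. J. Phys. USSR 10, 25-34, (1946).

\bibitem{LZ} Z. Lin, C. Zeng, Small BGK waves and nonlinear Landau damping. Comm. Math. Phys. 306, 291-331, (2011).

\bibitem{Loeper} G. Loeper, Uniqueness of the solution to the Vlasov-Poisson system with bounded density. J. Math. Pures Appl. 86, 68-79, (2006).

\bibitem{Luo} Y. Luo, Infinitely many plasma echo cascades and Sobolev norm divergence at the Gevrey-3 threshold. arXiv:2611.25540.

\bibitem{MV} C. Mouhot, C. Villani, On Landau damping. Acta Math. 207, 29-201, (2011).

\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings. Ann. of Math. 60, 383-396, (1954).

\bibitem{Zil} C. Zillinger, On echo chains in Landau damping: traveling wave-like solutions and Gevrey 3 as a linear stability threshold. Ann. PDE 7, (2021).

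\bibitem{Zw} M. Zworski, Semiclassical Analysis. American Mathematical Society, (2012).

\end{thebibliography}
\end{document}
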